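\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\boS}{\mathcal{S}}
\newcommand{\boT}{\mathcal{T}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\boV}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\osc}{osc}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{example}{Example}

\title{A general existence theorem for properly embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse to the halfspace theorem. If an end of a Riemannian
$3$-manifold is exhausted by strictly mean convex surfaces, it contains
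complete properly embedded minimal surfaces. No curvature bound, asymptotic
model or completeness of the metric is assumed. The result applies to every
Cartan--Hadamard $3$-manifold and to every strictly mean convex domain. It also
shows that every open set of every Riemannian $3$-manifold contains a complete
embedded minimal surface.
\end{abstract}

\section{Introduction}

Which regions of a Riemannian $3$-manifold contain a properly embedded minimal
surface? Halfspace theorems give negative answers. D.~Hoffman and W.~Meeks
\cite{HoMe} showed that a halfspace of $\R^3$ contains only planes. L.~Mazet
\cite{Maz} found a general principle behind this: it is enough that the region
be bounded by a parabolic minimal surface, and that the mean curvature of the
equidistant surfaces have the right sign (and the geometry be bounded).

The simplest case is an end foliated by compact surfaces. If their mean
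curvature vector never points to the compact part of the manifold, a connected
properly immersed minimal surface in the end is a leaf. With the opposite sign
there is no barrier, but existence does not follow. One can solve Plateau
problems in larger and larger domains, but the solutions may escape to infinity
or accumulate on themselves.

Existence is known when the geometry at infinity prevents this. V.~Bangert and
U.~Lang \cite{BaLa} treat pinched negative curvature. O.~Chodosh and D.~Ketover
\cite{ChKe}, and then Mazet and H.~Rosenberg \cite{MaRo}, find minimal planes in
asymptotically flat manifolds with no closed minimal surface. Min-max theory
gives surfaces of finite area when there is a mean \emph{concave} domain
\cite{Mon,Son}. In $\R^3$, the Weierstrass representation gives properly
\emph{immersed} surfaces in minimally convex domains \cite{ADFL}.

We prove that the sign alone is enough. The manifolds we consider have one end
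like those of the Plateau--Stein manifolds of M.~Gromov \cite{Gro}. The precise
statement is Theorem~\ref{main}.

\begin{thm*}
Let $M$ be a Riemannian $3$-manifold, not necessarily complete. Assume that an
end of $M$ is exhausted by the level sets of a Morse function $f$, and that
these are compact and strictly mean convex.
\begin{enumerate}
\item The end contains complete minimal surfaces that are properly embedded in
$M$. Their union is dense in the end.
\item Let $\Sigma$ be a compact embedded minimal surface with no closed
component, whose boundary lies in the part $\{f>c\}$ of the end. Then $\Sigma$
is a smooth limit, in $\{f\le c\}$, of complete properly embedded minimal
surfaces of $M$.
\end{enumerate}
\end{thm*}

The hypothesis cannot be weakened to $H\ge0$: the end
$\mathbb{S}^2\times[0,\infty)$ contains only the slices. With the opposite sign,
a hyperbolic cusp contains no properly immersed minimal surface.

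As far as we know, the first assertion is new even for Cartan--Hadamard
manifolds and for general asymptotically conical ends. Applied to a small
geodesic ball, it shows that \emph{in no Riemannian $3$-manifold does a
halfspace theorem hold for complete embedded minimal surfaces}. This is the
embedded form of the Calabi--Yau problem, for an arbitrary metric. In $\R^3$,
N.~Nadirashvili \cite{Nad} constructed bounded complete immersed examples, while
complete embedded surfaces of finite topology are proper \cite{CoMi} (see also
\cite{MePeRo}). Complete embedded non-proper examples were known in
$\mathbb{H}^3$ \cite{Cos}, in $\mathbb{H}^2\times\R$ \cite{RoTi} and in higher
dimensions \cite{ArMc}. We do not control the topology of our surfaces, and by
\cite{CoMi} it cannot be finite in general.

The proof pushes the boundary of a compact minimal surface to infinity by small
steps, as in Grauert's bumping method. In one step we bend the surface out of
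the way, so that it is no longer minimal. We cancel its mean curvature by
attaching many small catenoidal necks, which play the role of the poles in
Runge's theorem. Each neck leads to a new sheet. Finally we remove the
intersections with Scherk surfaces.

Desingularization by Scherk surfaces goes back to M.~Traizet \cite{Tra} and
N.~Kapouleas \cite{Kap1}. A general theorem for double curves was announced by
Kapouleas, with an outline of proof \cite{Kap2}. We prove the version that we
need. It combines an expansion to high order with a polynomial bound for the
inverse operator, as in \cite{MaMaPa}. Completeness comes from a labyrinth of
the kind used for complex hypersurfaces in \cite{Glo,AGL}.

Section~\ref{prelim} collects facts on Jacobi fields and Scherk surfaces. In
Section~\ref{secdesing} we remove double curves, and in Section~\ref{secnecks}
we replace mean curvature by necks. The main theorem is stated and proved in
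Section~\ref{secmain}. The last section gives examples.

\section{Preliminaries}\label{prelim}

All manifolds and metrics are smooth. We use the standard elliptic estimates of
\cite{GiTr} freely.

\subsection{Pieces and Jacobi fields}

A \emph{piece} is a compact immersed minimal surface with smooth boundary and no
closed component. To \emph{shrink} it is to remove an arbitrarily thin collar. A
piece may be one-sided, so the second fundamental form $A$, its trace $H$ and
the normal variations take values in the normal bundle. The Jacobi operator is
$L=\Delta+|A|^2+Ric(n,n)$. We say that $\Sigma'$ is \emph{close to $\Sigma$
over} a closed set $K$ if, near $K$, $\Sigma'$ is a normal graph over $\Sigma$
that is as small as we wish in $C^\infty$.

Let $V$ be an ambient vector field with normal part $V^\perp$. Moving a minimal
surface by the flow of $V$ amounts to pulling back the metric. This gives
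\begin{equation}\label{LV}
LV^\perp=-2\la\nabla V,A\ra+R(V),
\end{equation}
where $R(V)$ is linear in $\nabla^2V$, with coefficients that depend smoothly on
the point and the tangent plane. If $H\ne0$, there are further terms linear in
$H$ and $\nabla H$.

\begin{lem}\label{flex}
After shrinking a piece, the following holds.
\begin{enumerate}
\item The Dirichlet problem for $L$ is uniquely solvable.
\item Jacobi fields have arbitrary $1$-jets at any finite set of interior
points.
\item Every finite dimensional space of Jacobi fields is tangent to a family of
minimal immersions.
\end{enumerate}
\end{lem}

\begin{proof}
By unique continuation, the Dirichlet eigenvalues increase strictly when we
shrink. This gives (1), and (3) follows from the implicit function theorem.
Suppose that a distribution $T$ of order at most one, with finite support,
annihilates all Jacobi fields. Solve $LG=T$ with $G=0$ on the boundary. By
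Green's formula the normal derivative of $G$ also vanishes, so $G$ has finite
support by unique continuation. If $G\neq0$, $LG$ has order at least two. Hence
$T=0$.
\end{proof}

Assertion (1) holds in the same way for any symmetric second order elliptic
operator on a compact surface with no closed component.

\subsection{Mean convex ends and boxes}\label{boxes}

\begin{defn}
A smooth function $f:M\to\R$ \emph{exhausts a mean convex end} if
\begin{enumerate}
\item $f$ is not bounded above and $\{0\le f\le c\}$ is compact for every $c$;
\item near $\{f\ge0\}$, $f$ is a Morse function and, at each regular point,
$\nabla^2f$ has positive trace on $\ker df$.
\end{enumerate}
\end{defn}

Applying (2) near a critical point, we see that its index is at most one. It
follows that the restriction of $f$ to a minimal surface has no local maximum in
$\{f\ge0\}$.

Through each $p\in\{f\ge0\}$ there is a minimal disk $D_p$ on which $f$ has a
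nondegenerate minimum at $p$. Indeed, after a dilation, the implicit function
theorem gives small minimal disks with any tangent plane and with second
fundamental form close to any given traceless form. At a regular point, take the
tangent plane of the level set and the traceless part of its second fundamental
form. At a critical point, take a plane on which $\nabla^2f$ is positive. The
size of $D_p$ and the nondegeneracy are uniform on compact sets of regular
points.

A \emph{box} is an embedded cylinder $D\times[z^-,z^+]$, with $D$ a closed disk,
whose slices $D\times\{z\}$ are minimal. We call $z$ the height, $\partial
D\times[z^-,z^+]$ the side and $D\times\{z^\pm\}$ the faces. A small minimal disk
is strictly stable, so it is the middle slice of arbitrarily thin boxes.

\subsection{Scherk surfaces}

For $a_1,a_2>0$ with $a_1^2+a_2^2=1$, the Scherk surface $\boS\subset\R^2\times\R$
is
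$$
a_1^2\cosh(Y_1/a_1)-a_2^2\cosh(Y_2/a_2)=\cos\theta .
$$
It is embedded and minimal. Its four wings converge exponentially to halfplanes
parallel to $Y_1/a_1=\pm Y_2/a_2$. Let $e=\partial_\theta$, and let $L_0$ be the
Jacobi operator of $\boS$. The Gauss map $n$ identifies one period of $\boS$
conformally with the sphere minus four points of the equator, and it turns $L_0$
into a multiple of $\Delta_{\mathbb{S}^2}+2$. The fields $v^\perp$, $v\in\R^3$,
become the linear functions. Each half period $\{j\pi\le\theta\le(j+1)\pi\}$
becomes a hemisphere.

\begin{lem}\label{cell}
Let $F$ be a periodic section, rapidly decreasing along the wings. All integrals
are over one period.
\begin{enumerate}
\item If $\int F\cdot e^\perp=0$, then $L_0w=F$ has a periodic solution that is,
on each wing, an affine function of the distance along the wing plus a rapidly
decreasing term. If $\int F\cdot v^\perp=0$ for all $v$, we can take $w$
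bounded.
\item If $T$ is a constant matrix, $\int\la T,A\ra\cdot v^\perp=0$ for all $v$.
\item Let $W=(\theta Y,\theta^2/2)$. Then $L_0W^\perp$ is periodic and rapidly
decreasing, and $\int e^\perp\cdot L_0W^\perp\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On the sphere, we may add Dirac masses at the four punctures to the right
hand side. They produce the linear growth. The punctures span the equatorial
plane, so the only remaining condition is orthogonality to $e^\perp$.

(2) The symmetry $-\mathrm{Id}$ of $\boS$ preserves $\la T,A\ra$ and reverses
$v^\perp$.

(3) Changing the origin of $\theta$ changes $W$ by a dilation field and a
constant field. These give Jacobi fields, so $L_0W^\perp$ is periodic. On a wing
$W^\perp$ is a multiple of $\theta$ up to exponentially small terms, which gives
the decay. By symmetry we may assume $a_1\le a_2$. By Green's formula on
$\{0\le\theta\le2\pi\}$, the integral is
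$$
-2\pi\int_{\boS\cap\{\theta=0\}}(Y\cdot n)\,\partial_\theta(e\cdot n).
$$
Orient $\boS$ by the gradient of $a_1^2\cosh\xi_1-a_2^2\cosh\xi_2-\cos\theta$,
where $\xi_i=Y_i/a_i$. On $\theta=0$ we have $\partial_\theta(e\cdot n)>0$, and
$Y\cdot n$ has the sign of $a_1^2\xi_1\sinh\xi_1-a_2^2\xi_2\sinh\xi_2$. This is
positive, since $a_1^2\cosh\xi_1=1+a_2^2\cosh\xi_2$ implies $|\xi_1|>|\xi_2|$
and $a_1^2\sinh|\xi_1|>a_2^2\sinh|\xi_2|$.
\end{proof}

The next proof uses the comparison with hemispheres of S.~Montiel and A.~Ros
\cite{MoRo}.

\begin{lem}\label{liouville}
Let $\phi$ be a Jacobi field on $\boS$. Assume that for each point $x$ of the
axis there is a vector $v(x)$ with $|\phi(p)-v(x)^\perp|\le C(1+|p-x|)^{1/4}$
for all $p\in\boS$. Then $\phi=v^\perp$ for some $v$.
\end{lem}

\begin{proof}
Let $u(Y,\theta)=\phi(Y,\theta+2\pi)-\phi(Y,\theta)$. Gradient estimates for
$\phi-v(x)^\perp$ on the wings give $|u|+|\nabla u|\le C(1+|Y|)^{-3/4}$.

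Let $Q_j(u)$ be the integral of $|\nabla u|^2-|A|^2u^2$ over the $j$-th half
period. On the corresponding hemisphere, $u$ is an $H^1$ solution of $\Delta
u+2u=0$, and $e^\perp$ vanishes on the boundary. So $Q_j$ does not change if we
add a multiple of $e^\perp$ to $u$ to make its mean zero. The first nonzero
Neumann eigenvalue of the hemisphere is $2$. Hence $Q_j(u)\ge0$, with equality
only if $u$ is linear. In that case $u$ is a multiple of $e^\perp$, since it
decays along the wings.

A sum of consecutive $Q_j(u)$ equals two boundary integrals of
$u\,\partial_\theta u$, and these are uniformly bounded. So $Q_j(u)\to0$ as
$|j|\to\infty$. Therefore the translates of $u$ subconverge to multiples of
$e^\perp$, which vanish for $\theta\in\pi\Z$. By dominated convergence the
boundary integrals tend to $0$ along a subsequence. Thus all $Q_j(u)$ vanish and
$u=ce^\perp$.

Since $\phi$ grows sublinearly, $c=0$ and $\phi$ is periodic. On the sphere it
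is $o(\log)$ at the punctures. So it extends smoothly and is linear.
\end{proof}

\section{Desingularization of double curves}\label{secdesing}

\begin{prop}\label{desing}
Let $\Sigma$ be a piece. Let $\gamma\subset M$ be a connected embedded curve,
with an orientable neighborhood, which is the image of two disjoint curves of
$\Sigma$ along which the two sheets are transverse. Assume that $\gamma$ is
either closed and interior to both sheets, or an arc with ends on
$\partial\Sigma$. Shrink $\Sigma$ and, for an arc, remove arbitrarily small
neighborhoods of its ends from both sheets.

Then we can obtain a new piece by replacing the two sheets, in an arbitrarily
thin tube about $\gamma$, by an embedded surface, and by moving the rest by an
arbitrarily small amount in $C^\infty$.
\end{prop}

We pull back the metric to a thin abstract neighborhood of $\Sigma$ in which the
two sheets are glued along $\gamma$. So we may assume that $\Sigma$ is embedded
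away from $\gamma$. If $\gamma$ is closed, we assume that Lemma~\ref{flex}(1)
holds and we keep $\partial\Sigma$ fixed. If $\gamma$ is an arc, we impose no
boundary condition and we shrink $\Sigma$ finitely many times.

\subsection{Towers}

Choose coordinates $(y_1,y_2,s)$ near $\gamma$ in which the sheets are
$\{y_1=0\}$ and $\{y_2=0\}$. We ask that, along $\gamma$, $\partial_s$ be a unit
vector orthogonal to the $\partial_{y_i}$. If $\gamma$ is closed, $y$ may be
defined only up to $y\mapsto-y$. This is harmless, since it is a symmetry of the
Scherk surfaces. The metric at $(0,s)$ is a Euclidean metric on $\R^2\times\R$.
Let $\boS_s$ be a Scherk surface for this metric, smooth in $s$, with wings
parallel to the two coordinate planes.

Let $t>0$ be small. A \emph{phase} is a function $\psi(s)$ with $\psi'>0$. It may
depend smoothly on $t$. If $\gamma$ is closed, we require that $\psi$ increase
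by $2\pi$ along $\gamma$ and that $1/t$ be an integer. For
$\theta_0\in\R/2\pi\Z$ we put
$$
Y=\psi'(s)y/t,\qquad\theta=\psi(s)/t+\theta_0 .
$$
Near $\gamma$, the condition $(Y,\theta)\in\boS_s$ defines an embedded surface.
Its wings are graphs of size $O(t)$ over the four half sheets. We cut off these
graphs at a fixed distance from $\gamma$, and get a surface $\Sigma^0_t$ equal
to $\Sigma$ away from $\gamma$.

Let $\hat\Sigma$ be $\Sigma$ cut along the two curves. Let $\boT$ be the space
of families of functions (or sections) on $\Sigma^0_t$ which, up to
$O(t^\infty)$, have the form
$$
u=u_{in}(s,Y,\theta,t)+\chi(|Y|)\,u_{out}(p,t).
$$
Here $u_{in}$ is smooth up to $t=0$, periodic in $\theta$, and rapidly
decreasing in $Y$ with all its derivatives. The cutoff $\chi$ is $0$ on the core
and $1$ far along the wings, $p$ is the projection to $\hat\Sigma$, and $u_{out}$
is smooth on $\hat\Sigma\times[0,t_0]$. Neither function depends on $\theta_0$.

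The \emph{outer limit} of $u$ is $u_{out}(\cdot,0)$. Its \emph{inner limit} is
the limit as $t\to0$ with $(s,Y,\theta)$ fixed. Let $\boT_0$ be the subspace
where $u_{out}=0$. The space $\boT$ contains the restrictions of smooth ambient
functions. It is stable under products, under composition with smooth functions,
and under $t\nabla$. By Taylor's formula, $u\in\boT_0+t\boT$ if its outer limit
vanishes, and $u\in t\boT$ if both limits vanish.

A \emph{tower} is a surface $\Phi_t(\text{graph of }tu\text{ over }\Sigma_t^0)$,
where $u\in\boT$ has zero inner limit and $\Phi_t$ is a diffeomorphism, smooth
in $t$, with $\Phi_0=\mathrm{id}$. We regard $\Phi_t$ as a change of the metric.
On a tower, the tangent plane is in $\boT$ and $tA\in\boT_0+t\boT$. The inner
limit of $t^2L$ is $\psi'^2L_0$.

Fix a cutoff $\chi_0(|Y|)\ge0$ with compact support, equal to $1$ on the core,
and put $\zeta=\chi_0e^\perp\in\boT_0$.

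\begin{lem}\label{formal}
For every integer $K$ and every phase $\psi$, there is a tower $\Sigma_t[\psi]$
with $H\in\lambda(s,t)\zeta+t^K\boT$. It depends smoothly on parameters in
$\psi$, and
$$
\lambda(s,0)=a(s)\,\psi''/\psi'+c(s),
$$
where $a$ and $c$ do not depend on $\psi$ and $a$ does not vanish.
\end{lem}

\begin{proof}
Since $\boS_s$ and $\Sigma$ are minimal, $H\in\boT_0+t\boT$ on $\Sigma_t^0$.
Assume that $H-\lambda\zeta\in t^k(\boT_0+t\boT)$ for some $k\ge0$. We gain one
order in three moves. In each move, the terms that are quadratic in the
displacement lie in $t^{k+1}(\boT_0+t\boT)$.

First, add to $\lambda$ a multiple of $t^k$, so that the inner limit of
$t^{-k}(H-\lambda\zeta)$ is orthogonal to $e^\perp$ for each $s$.
Lemma~\ref{cell}(1) gives $w$, smooth in $s$, such that the normal displacement
$t^{k+2}w$ cancels this limit. We cut off $w$ at a fixed distance from $\gamma$.
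Since $t|Y|=\psi'|y|$, $tw$ is in $\boT$ and has zero inner limit. The error is
now in $t^{k+1}\boT$. Let $t^{k+1}F$ be its leading outer term.

Second, solve $LU=-F$ on $\Sigma$. By Borel's lemma there is $U'$, smooth on
$\hat\Sigma$, supported near $\gamma$ and vanishing to second order on it, such
that $F+LU'$ is smooth across $\gamma$. By Lemma~\ref{flex}(1) we get $U=U'+U''$
with $U''$ smooth. Since the sheets are transverse, $U''=V^\perp$ for an ambient
field $V$. Apply the displacement $t^{k+1}U'$ and the flow of $t^{k+1}V$. This
cancels $F$. By \eqref{LV}, the only new term of order $t^k$ has inner limit
$\la T(s),A\ra$ for some matrix $T(s)$.

Third, by Lemma~\ref{cell}(1) and (2), this term is cancelled by a displacement
$t^{k+2}w$ with $w$ bounded. Its outer effect is of order $t^{k+2}$. So the
error lies in $t^{k+1}(\boT_0+t\boT)$.

It remains to find $\lambda(s_0,0)$. Put $\ell=t/\psi'(s_0)$, $q=\psi''/\psi'$
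at $s_0$, and $(y,s)=(\ell\tilde y,s_0+\ell\tilde s)$. Then
$$
Y=\tilde y+\ell q\tilde s\tilde y+O(\ell^2),\qquad
\theta=\mathrm{const}+\tilde s+\ell q\tilde s^2/2+O(\ell^2).
$$
So, to first order in $\ell$, the dilated surface is $\boS_{s_0}$ moved by
$-\ell qW$. The other first order terms come from the metric and from the
variation of $\boS_s$, and they do not involve $\psi$. Hence the inner limit of
$H$ is $-qL_0W^\perp$ plus a term independent of $\psi$. We conclude by
Lemma~\ref{cell}(3).
\end{proof}

Let $J_b$ be the normal velocity of $\Sigma_t[\psi+\eps b]$ at $\eps=0$. Then
\begin{equation}\label{Jb}
J_b=-(b/\psi')\,e^\perp+O(t).
\end{equation}
The normal velocity for a change of $\theta_0$ is $tJ_1$.

We now choose the phase. Since $\psi''/\psi'=(\log\psi')'$, we can solve
$\lambda(\cdot,0)=\mu a$ with $\mu$ constant. For an arc we take $\mu=0$. For a
closed curve, $\mu$ is determined by the periodicity of $\psi'$. The linearized
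operator $(b,\mu)\mapsto a\,(b'/\psi')'-\mu a$ is onto, with $b$ periodic in the
closed case and $\mu=0$ for an arc. So we can correct $\psi$ by a polynomial in
$t$ to get $\lambda=\mu(t)a+O(t^K)$.

In the closed case, the area is a periodic function of $\theta_0$, so $\int
H\cdot J_1$ has zero average in $\theta_0$. By \eqref{Jb}, $\int a\zeta\cdot J_1$
has a fixed sign and is of order exactly $t$. Hence $\mu(t)=O(t^{K-1})$.

From now on $K$ is large and $\Sigma_t$ is the tower with this phase. It has
$H\in t^{K-1}\boT$. Differentiating the identity of Lemma~\ref{formal} in $\eps$
costs a factor $t^{-1}$ in the remainder, so
\begin{equation}\label{LJb}
LJ_b=\big(a\,(b'/\psi')'+O(t)\big)\zeta+O(t^{K-3}),\qquad LJ_1=O(t^{K-3}).
\end{equation}

\subsection{The linear estimate}

If $\gamma$ is an arc, we call a section $\phi$ on $\Sigma_t$ \emph{admissible}
when it vanishes on a fixed neighborhood of the boundary. If $\gamma$ is closed,
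we require instead that $\phi=0$ on $\partial\Sigma_t$ and
$\int\phi\cdot\zeta=0$.

\begin{lem}\label{linear}
For small $t$, every admissible $\phi$ satisfies $\|\phi\|_\infty\le
t^{-2}\|L\phi\|_{L^2}$.
\end{lem}

\begin{proof}
Otherwise there is a sequence $t\to0$ with $\|\phi\|_\infty=1$ and
$\|L\phi\|_{L^2}\le t^2$. For $x\in\gamma$ and $C_0t\le r\le r_0$, put
$$
\osc(x,r)=\min_{v\in\R^3}\ \sup_{\Sigma_t\cap B(x,r)}|\phi-v^\perp|,\qquad
\Lambda=\sup_{x,r}r^{-1/4}\osc(x,r).
$$
Here $v$ is constant in the coordinates $(y,s)$. We take $C_0$ so large that the
balls contain the core of a full period. Then $\sup|v^\perp|\ge c|v|$ on them.
Comparing the minimizers on dyadic balls, we get vectors $v(x)$ with
\begin{equation}\label{holder}
\begin{split}
|\phi(p)-v(x)^\perp|&\le C\Lambda(t+|p-x|)^{1/4},\\
|v(x)-v(x')|&\le C\Lambda(t+|x-x'|)^{1/4}.
\end{split}
\end{equation}

\begin{claim}\label{limit}
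Assume that $\Lambda$ is bounded. Along a subsequence, $\phi$ converges off
$\gamma$ to a Jacobi field $\phi_\infty$ of $\Sigma$ that is smooth across
$\gamma$. Also, $v$ converges uniformly to a continuous field, whose components
normal to the two sheets are the values of $\phi_\infty$.
\end{claim}

\begin{proof}
The convergence, and the continuity of $\phi_\infty$ on each sheet, follow from
\eqref{holder} and elliptic estimates. Let $V$ be an ambient field supported
near an interior point of $\gamma$. We have $\int\phi\cdot LV^\perp=\int
V^\perp\cdot L\phi\to0$.

In \eqref{LV}, only $\la\nabla V,A\ra$ can concentrate on $\gamma$: it has size
$1/t$ on an area of order $t$. In this term we may, on each period, replace
$\phi$ by $v(x)^\perp$, $\nabla V$ by a constant and the tower by a Scherk
surface. The total error is $o(1)$, and what remains vanishes by
Lemma~\ref{cell}(2). So $\int_\Sigma\phi_\infty\cdot LV^\perp=0$. Every smooth
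section on $\Sigma$ is of the form $V^\perp$, so $\phi_\infty$ is a weak
solution.
\end{proof}

\begin{claim}\label{bounded}
$\Lambda$ is bounded.
\end{claim}

\begin{proof}
We argue by scaling, as in \cite{Sim}. Assume $\Lambda\to\infty$ and choose
$(x,r)$ with $\osc(x,r)\ge\Lambda r^{1/4}/2$. Then $r\to0$. Let $v_0$ be the
minimizer at $(x,r)$; it is bounded. Dilate by $1/r$ about $x$ and put
$$
u=(\phi-v_0^\perp)/(\Lambda r^{1/4}).
$$
The dilated surface is a tower with parameter $\tau=t/r$. Its data depend
smoothly on $x$ and on $r\ge0$. For $r=0$ it is a Scherk surface in Euclidean
space. The section $u$ is locally bounded and satisfies \eqref{holder} with $1$
in place of $\Lambda$ and $\tau$ in place of $t$. Its oscillation on the unit
ball is at least $1/2$. We show that this oscillation tends to $0$.

By \eqref{LV}, $Lv_0^\perp=O(r)(1+|A|)$ in the dilated metric. If $\tau$ stays
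away from $0$, then $Lu\to0$ in $L^2_{loc}$, and $u$ converges to a Jacobi field
on a Scherk surface. By Lemma~\ref{liouville} the limit is some $v^\perp$, and
we are done.

Assume $\tau\to0$. Then $Lu\to0$ in $L^1_{loc}$, and in $L^2_{loc}$ off the
axis, so the proof of Claim~\ref{limit} applies. On each of the two limit
planes, the limit of $u$ is harmonic and grows sublinearly. So it is constant,
and after adjusting $v_0$ it is $0$. The limit field on the axis is then
$\beta(s)e$, with $\beta$ of sublinear growth. It is enough to show that
$\beta''=0$.

Let $b(s)$ have compact support. Let $V$ be the field
$b\,\partial_s+b'(y_1\partial_{y_1}+y_2\partial_{y_2})$, cut off in $y$. It is
tangent to both sheets, so $LV^\perp\in\tau^{-1}\boT_0+\tau\boT$. By \eqref{LV},
the term of order $\tau^{-1}$ has the form $\la T(s),A\ra$. As in the third move
above, we cancel it by a bounded $w$. This gives a compactly supported section
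$$
J=V^\perp+\tau w=b\,e^\perp+O(\tau),\qquad LJ=F+O(\tau),
$$
with $F(s,Y,\theta)$ rapidly decreasing and smooth in $r$. For $r=0$, the first
three terms of the Taylor expansion of $V$ on the axis are a translation, a
dilation and $b''W$. So for $r=0$ we have $w=0$ and $F=b''L_0W^\perp$. Since
$u\to0$ on the planes, Lemma~\ref{cell}(3) gives
$$
\int u\cdot LJ=\tau\Big(c\int\beta b''+o(1)\Big),\qquad c\ne0 .
$$

On the other hand, $\int u\cdot LJ=\int J\cdot Lu$. The term $L\phi$ contributes
$O(t^2)=o(\tau)$. In $\int J\cdot Lv_0^\perp$, the leading term on each period
vanishes by \eqref{LV} and Lemma~\ref{cell}(2). So each of the $O(1/\tau)$
periods contributes $O(r\tau^2)$. After division by $\Lambda r^{1/4}$, the total
is $o(\tau)$. Hence $\int\beta b''=0$.
\end{proof}

We now apply Claim~\ref{limit}. We have $\phi_\infty=0$, by Lemma~\ref{flex}(1)
in the closed case and by unique continuation for an arc. So $v$ converges to
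$\beta e$. Next, $\int\phi\cdot LJ_b=\int J_b\cdot L\phi=o(t)$. By \eqref{LJb}
this gives
$$
\int_\gamma B\,(b'/\psi')'\,ds=0\quad\text{for all }b,\qquad B=\beta am/\psi',
$$
where $m(s)>0$ is the integral of $\zeta\cdot e^\perp$ over a period of
$\boS_s$. Thus $B'/\psi'$ is constant. For an arc, $B$ vanishes near the ends,
so $\beta=0$. For a closed curve, $B$ is periodic, hence constant. Then $\beta$
has a fixed sign or is zero, and $\int\phi\cdot\zeta=0$ gives $\beta=0$. By
\eqref{holder}, $\|\phi\|_\infty\to0$, a contradiction.
\end{proof}

\subsection{End of the proof of Proposition~\ref{desing}}

Below, the exponents $p$ do not depend on $K$. The nonlinear part of the mean
curvature of a normal graph over $\Sigma_t$ satisfies the usual quadratic
estimate in H\"older norms, with a constant $t^{-p}$.

Let $\gamma$ be an arc. By Lemma~\ref{linear} and the Riesz representation
theorem, $Lu=F$ has a weak solution in the interior, linear in $F$, with
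$\|u\|_{L^2}\le Ct^{-2}\|F\|_{L^2}$. We shrink $\Sigma_t$, extend the data and
use interior estimates. This gives a right inverse $C^{0,\alpha}\to C^{2,\alpha}$
of norm at most $t^{-p}$. For $K$ large, the contraction principle gives a
minimal graph over $\Sigma_t$, of size $O(t^{K/2})$ in $C^{2,\alpha}$.

Let $\gamma$ be closed. Suppose that $\phi$ is admissible and
$L\phi-\mu\zeta=F$ with $\mu\in\R$. Pairing with $J_1$ gives $t|\mu|\le
C\|F\|_{L^2}+Ct^{K-3}\|\phi\|_\infty$. Together with Lemma~\ref{linear}, this
shows that the index zero operator $(\phi,\mu)\mapsto L\phi-\mu\zeta$ has an
inverse of norm at most $t^{-p}$. So for each $\theta_0$ there is a graph over
$\Sigma_t$ with $H=\mu(\theta_0)\zeta$ and with the same boundary. The graph
function and its derivative in $\theta_0$ are $O(t^{K/2})$. The derivative of
the area in $\theta_0$ is therefore $\mu(\theta_0)$ times a nonzero factor. At a
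maximum of the area, $\mu=0$.

In both cases the graph is embedded near $\gamma$, since the normal injectivity
radius of $\Sigma_t$ is at least $ct$. It converges smoothly to $\Sigma$ away
from $\gamma$. \qed

\subsection{Merging two embedded parts}

\begin{lem}\label{merge}
Let $F_1,F_2$ be compact domains of a piece $\Sigma$, with disjoint interiors,
each of them embedded in $M$. Consider the pairs of distinct points $p_1\in
F_1$, $p_2\in F_2$ with the same image. Assume that these images lie in a box,
and that $p_i$ is never on a component of $\partial F_i$ interior to $\Sigma$.
Assume also that every other component of $\partial F_i$ lies in
$\partial\Sigma$.

Then we can make $F_1\cup F_2$ embedded, by modifying the piece in an
arbitrarily small neighborhood of these images and of $\partial\Sigma$, and by
an arbitrarily small perturbation elsewhere.
\end{lem}

\begin{proof}
These pairs form a compact set. By Lemma~\ref{flex}, there is a finite
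dimensional family $X_\lambda$ of minimal immersions such that
$(\lambda,p_1,p_2)\mapsto(X_\lambda(p_1),X_\lambda(p_2))$ is transverse to the
diagonal near this set. By Sard's theorem, we may assume that $F_1$ and $F_2$,
and their boundaries, are transverse. They then cross along finitely many
disjoint curves, which are closed or end on $\partial\Sigma$. Apply
Proposition~\ref{desing} to one curve after another. The remaining curves
persist by transversality.
\end{proof}

\section{Replacing mean curvature by necks}\label{secnecks}

Lemma~\ref{merge} cannot treat a double curve that crosses itself. We therefore
need a construction whose result splits into embedded parts, attached along
circles that no other sheet meets.

\begin{prop}\label{necks}
Let $O$ be the interior of a box. Let $S\subset M$ be a compact embedded surface
with no closed component. Assume that its mean curvature is supported in a
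compact set $P\subset O\setminus\partial S$, on which $z|_S$ has no critical
point. Let $U\subset O$ be a neighborhood of $P$. After shrinking $S$, there is
a piece $\Sigma=S'\cup K_1\cup\dots\cup K_k$ with the following properties.
\begin{enumerate}
\item $S'$ is embedded. It is obtained from $S$ by removing arbitrarily small
disjoint disks in $U$ and by an arbitrarily $C^0$-small motion, which is
$C^\infty$-small outside $U$. The disks leave boundary circles $\Gamma_j$.
\item $K_j$ is attached to $S'$ along $\Gamma_j$. It lies in the box, at heights
in $z(U)$, and the rest of its boundary is on the side. It is the union, along a
circle, of two embedded parts, which cross only away from this circle and from
$\Gamma_j$.
\item Each $\Gamma_j$ has a neighborhood in $M$ that meets $\Sigma$ only in an
embedded annulus.
\end{enumerate}
\end{prop}

Near $\Gamma_j$ the surface is a very small catenoid. The part $K_j$ is close to
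a larger catenoid, tangent to $S$, whose ends follow the slices of the box.

\subsection{Position of the necks}

We describe surfaces near $S$ as graphs along a transverse direction $\nu$. Near
$P$ we choose $\nu$ tangent to the slices, so that passing to a graph does not
change heights. Let $\boM(v)$ be the Euler--Lagrange operator of the area of the
graph of $v$. It is in divergence form, and $\boM(0)$ is supported in $P$. After
shrinking $S$, its linearization $\boM'$ at $0$ has a Dirichlet inverse $G$.

Let $h$ be small, and put
$$
\sigma=\tfrac1{100},\quad\alpha=\tfrac\sigma{10},\quad\delta=1+\alpha,\quad
\rho=h^{1+2\sigma},\quad d=h^{1+4\sigma}.
$$
Note that $hd=\rho^2$. All constants, including those in $\asymp$, are
independent of $h$ and of the neck considered.

Cover $P$ by finitely many coordinate rectangles of $S$, inside $U$, with $z$ as
second coordinate. Use a partition of unity to write $\boM(0)$ as a sum of terms
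supported in these rectangles. Cut the rectangles into columns of width $\asymp
h^\sigma$, and number all the columns from $1$ to $N\asymp h^{-\sigma}$. Tile
the $i$-th column by cells of width $\asymp d$ and height $h$, centered at the
heights $h(\Z+i/N)$.

In each cell that meets the support of the corresponding term, choose two points
at the central height. We take them at distance $\asymp d$ from each other and
from the vertical sides. Give them masses $\mu_j$ with $|\mu_j|\asymp\rho^2$,
whose sum is minus the integral of that term over the cell. We call the points
$p_j$. Two of them either have heights that differ by at least $ch^{1+\sigma}$,
or lie in the same \emph{row}: the same column, at the same height.

\subsection{The approximate surface}

Let $\boV$ be the set of $v$, vanishing on $\partial S$, with
$$
\|v\|_{C^{1,\alpha}}\le h^{1/10},\qquad\|v\|_{C^{2,\alpha}}\le h^{-5\sigma}.
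$$
Fix $v\in\boV$. Let $q_j$ be the point of its graph over $p_j$, and $\Pi_j$ the
tangent plane there. Use coordinates $\xi$ on $S$ centered at $p_j$. Let
$\ell_j$ be the $1$-jet of $v$ at $p_j$, and $|\cdot|_j$ the norm on $\xi$
induced by $\Pi_j$.

Freeze the metric at $q_j$. For this Euclidean metric, take a catenoid $C_j$ of
neck size $r$, with axis normal to $\Pi_j$ and center on the line $\xi=0$. For
$|\xi|\ge Rr$, with $R$ a large constant, one of its ends is the graph of
$\ell_j+P_j$. If the center is suitably placed, at distance $O(r\log(1/h))$ from
$q_j$, then
$$
P_j=\kappa\log(|\xi|_j/d)+O\big(r^2\log(1/h)/|\xi|\big),\qquad|\kappa|\asymp r,
$$
with the corresponding bounds on derivatives.

Let $\chi_d$ be a cutoff at scale $d$, equal to $1$ near $p_j$ and supported in
the cell, away from the supports of the other such cutoffs. Apply the frozen
linearized operator to $\chi_d\kappa\log(|\xi|_j/d)$. Off the origin this gives
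a smooth function $b_j$, supported where $|\xi|\asymp d$, whose integral is a
nonzero multiple of $\kappa$. We choose $r$, and the end of $C_j$ that is used,
so that $\int b_j=\mu_j$. Then $r\asymp\rho^2$ and $|b_j|\le Ch^{-4\sigma}$.

Let $\chi_r$ be $0$ for $|\xi|\le Rr$ and $1$ for $|\xi|\ge2Rr$. Near $p_j$,
replace $v$ by
$$
\ell_j+\chi_r(v-\ell_j)+\chi_dP_j,
$$
and continue this graph by the neck of $C_j$.

Next take a catenoid $K_j^0$ of neck size $\rho$, for the frozen metric in the
coordinates of the box. We take its axis normal to the slices and we cut it
along the side. The plane $\Pi_j$ makes a definite angle with the slices. So
$K_j^0$ has a point with tangent plane parallel to $\Pi_j$, at distance
$O(\rho)$ from its center. We put this point on the axis of $C_j$. We then join
the second end of $C_j$ to $K_j^0$ by the same formula, with $\rho$ in place of
$d$. This requires that the point be at distance $O(r\log(1/h))$ from $q_j$.

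Let $x$ denote the distance to the center of $C_j$. The waist of $C_j$ separates
an \emph{$S$-side} from a \emph{$K$-side}. The following bounds hold in the
scale invariant $C^{0,\alpha}$ norm on balls of radius $\asymp x$:
\begin{align}
|H|&\le C\rho/x&&\text{on the $K$-side},\label{errK}\\
|\boM-\chi_r\boM(v)-b_j|&\le Ch^{-6\sigma}r/x&&\text{on the $S$-side, for }x\le
Cd.\label{errS}
\end{align}
To check them, note that each profile solves the frozen equation. Its first and
second derivatives are $O(r/x)$ and $O(r/x^2)$.

On the $S$-side, the coefficients of the equation differ from the frozen ones by
$O(h^{-5\sigma}x+r\log(1/h))$, and $|\nabla^2v|\le h^{-5\sigma}$. The cross terms
are thus $O(h^{-6\sigma}r/x)$. The errors due to $\chi_r$, and to the remainder
in $P_j$ where $\chi_d$ varies, obey the same bound.

On the $K$-side, for $x\le C\rho$, the cross terms are $O(r/(\rho x))$ and the
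metric contributes $O(1)$. For $x\ge C\rho$, the ends of $K_j^0$ are graphs over
a slice with derivatives $O(\rho/x)$ and $O(\rho/x^2)$. Since all slices are
minimal, the equation has no term of order zero, and the error is $O(\rho/x)$.

\subsection{Solving the equation near one neck}

Put $x_0=rh^{-2/5}$, so that $r\ll x_0\ll d$. Let $G_j$ consist of the $K$-side
and of the part $|\xi|\le2x_0$ of the $S$-side. We perturb $G_j$ along a smooth
transverse field, which is $\nu$ on the $S$-side for $|\xi|\ge Rr$ and
$\partial_z$ on the ends of $K_j^0$. We use the weight
$$
\omega=x^\delta\ \text{ on the $K$-side},\qquad\omega=r^{2\delta}x^{-\delta}\
\text{ on the $S$-side}.
$$
A perturbation $w$ is measured by the supremum of $\omega^{-1}$ times its scale
invariant $C^{2,\alpha}$ norm. An error is measured in the same way in
$C^{0,\alpha}$, with the factor $x^2\omega^{-1}$. Such norms are classical in
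gluing problems, see \cite{MaPa}.

\begin{claim}\label{inverse}
The linearized operator on $G_j$ has a uniformly bounded right inverse.
\end{claim}

\begin{proof}
We use the following fact \cite{LoMc,MaPa}. On a surface with cylindrical ends,
consider a symmetric operator that converges exponentially to the Laplacian of
$\R\times\R/2\pi\Z$. It is Fredholm for non-integer exponential weights. It is
onto if it has no kernel for the opposite weight. There are three models.

(i) The unit catenoid, with operator
$\partial_t^2+\partial_\theta^2+2/\cosh^2t$ and weight $e^{\delta t}$. Consider
a Jacobi field that is $O(e^{-\delta t})$. Its Fourier modes $0,\pm1$ vanish,
because they cannot decay so fast at $+\infty$. Its other modes decay at both
ends, so they vanish by the maximum principle. Hence the operator is onto.

(ii) The unit catenoid with a marked point $q$, and weight $|X-q|^\delta$. For
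the same reason we can solve the equation with growth $|X|^\delta$ at both ends.
Near $q$ the solution is affine up to $O(|X-q|^\delta)$. We subtract the
Jacobi field of a translation with the same $1$-jet at $q$. This is possible
because the Gauss map is a local diffeomorphism.

(iii) A slice of the box with a marked interior point $q$, and weight
$|X-q|^\delta$. We solve the equation and correct the $1$-jet at $q$ by
Lemma~\ref{flex}(2).

These models vary in compact families, and we can choose right inverses that
depend continuously on them. Split the data on $G_j$ along the circles
$x=\rho^{3/2}$ and $x=\rho^{1/2}$ of the $K$-side. Apply (i) to the neck, (ii) to
the core of $K_j^0$, and (iii) to its two ends. Multiply the results by cutoffs
that go from $1$ to $0$ over a further range of $\log x$ of length
$\frac14\log(1/\rho)$. The weights of the models agree with $\omega$, so the
commutators have norm $O(1/\log(1/\rho))$. On the support of each cutoff, the
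rescaled operator converges to its model. We thus get a right inverse up to
$o(1)$, and we conclude with a Neumann series.
\end{proof}

We solve on $G_j$ the equation $\boM=\chi_r\boM(v)$ on the $S$-side and $H=0$ on
the $K$-side. Put $E=\rho^{3-2\delta}$. By \eqref{errK}, the error on the
$K$-side has norm at most $C\rho r^{1-\delta}\le CE$. By \eqref{errS}, the error
on the $S$-side has norm at most
$$
Ch^{-6\sigma}r^{2-\delta}(x_0/r)^{1+\delta}\le CE\,\rho\,
h^{-6\sigma-\frac25(1+\delta)}=o(E).
$$
Since $\omega\le Cx$, the nonlinear terms satisfy a uniform quadratic estimate.
The contraction principle gives a solution $w_j$ of norm at most $CE$.

\subsection{Solving the equation on $S$}

Cut off each $w_j$ between $|\xi|=x_0$ and $|\xi|=2x_0$ on the $S$-side. The
resulting surface is minimal on the $K$-sides. For $|\xi|\le x_0$ on the
$S$-sides it satisfies $\boM=\chi_r\boM(v)$. Elsewhere it satisfies
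$$
\boM=\boM(v)+\sum_jb_j+\mathcal{E}(v),
$$
where $\mathcal{E}(v)$ is supported in the annuli $x_0\le|\xi|\le Cd$. The cutoff
of $w_j$ contributes $O(E\omega(x_0)/x_0^2)=O(\rho^{-1}h^{6/5})$ to it, and
\eqref{errS} contributes $O(h^{2/5-6\sigma})$. Hence
$\|\mathcal{E}(v)\|_{C^{0,\alpha}}\le h^{1/7}$.

It is enough to solve $\boM(v)+\sum b_j+\mathcal{E}(v)=0$. Indeed $\boM(v)$ then
vanishes for $|\xi|\le x_0$, and the whole surface is minimal. We write this as
$$
v=-GF_0-G\big(\boM(v)-\boM(0)-\boM'v\big)-G\mathcal{E}(v),\qquad
F_0=\boM(0)+\sum_jb_j .
$$

The function $F_0$ is a sum of terms bounded by $Ch^{-4\sigma}$, each with zero
mean on a cell. The cells have diameter $O(h)$ and bounded overlap. By the
Poincar\'e inequality, $|\int F_0\phi|\le Ch^{1-4\sigma}\int|\nabla\phi|$. So
$\|GF_0\|_{W^{1,p}}\le C_ph^{1-4\sigma}$ for every $p<\infty$. Schauder estimates
give $\|GF_0\|_{C^{2,\alpha}}\le Ch^{-4\sigma-2\alpha}$. By interpolation,
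$\|GF_0\|_{C^{1,\alpha}}\le h^{1/2}$.

Because $\boM$ is in divergence form, the second term is
$O(\|v\|_{C^{1,\alpha}}^2)$ in $C^{1,\alpha}$. It is
$O(\|v\|_{C^{1,\alpha}}\|v\|_{C^{2,\alpha}})$ in $C^{2,\alpha}$. The third term
is $O(h^{1/7})$ in $C^{2,\alpha}$. So the right hand side maps $\boV$ to itself.
The construction of $w_j$ is also a contraction for the exponent $\alpha/2$, so
this map is continuous for the $C^{2,\alpha/2}$ topology. In this topology $\boV$
is compact, and Schauder's fixed point theorem gives a solution.

\subsection{End of the proof of Proposition~\ref{necks}}

Let $\Gamma_j$ be the perturbed waist of $C_j$, let $K_j$ be its $K$-side, and
let $S'$ be the rest. Assertion (1) follows from the estimates on $v$ and $w_j$.

On $K_j$, for $x\le Ch^\sigma$, we have $|w_j|\le CEx^\delta=o(\rho)$. So this
part is embedded, and beyond it each end is a graph over a slice. Cutting one of
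the ends along $x=\rho^{1/2}$ gives the two parts in (2). The heights on $K_j$
differ from $z(q_j)$ by at most
$$
C\rho\log(1/\rho)+CE=o(h^{1+\sigma}).
$$
This completes (2). The circle $\Gamma_i$ lies within $O(r\log(1/h))$ of $q_i$.
So $K_j$ does not meet $\Gamma_i$ if $p_i$ is in another row.

Let $p_i\neq p_j$ be in the same row, so that $q_i$ has $cd\le x\le Ch^\sigma$.
The slice through $q_j$ meets $K_j^0$ in a circle of radius $\asymp\rho$. Up to
$O(r\log(1/h))$, this circle is tangent at $q_j$ to the level curve of $z$ on
the graph of $v$. The chord $q_jq_i$ lies in the same slice and makes an angle
$O(h^{1/10}+x)$ with this tangent. Since $d/\rho=h^{2\sigma}$, this angle is
$o(\min(x/\rho,1))$. Hence
$$
\operatorname{dist}(q_i,K_j^0)\ge c\min(x^2/\rho,\rho).
$$
This is much larger than $r\log(1/h)+Ex^\delta$. So $K_j$ does not meet
$\Gamma_i$. Finally $S'\cup K_j$ is a small perturbation of $C_j$ near
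$\Gamma_j$. This proves (3). \qed

\section{The existence theorem}\label{secmain}

\begin{thm}\label{main}
Let $M$ be a Riemannian $3$-manifold without boundary, and let $f$ exhaust a
mean convex end. Let $c>0$, and let $\Sigma$ be an embedded piece with
$\partial\Sigma\subset\{f>c\}$ that meets $\{f<c\}$. Then there are complete,
properly embedded minimal surfaces in $M$, without boundary, that are close to
$\Sigma$ over $\{f\le c\}$.

In particular, $\{f>0\}$ contains connected, complete, noncompact minimal
surfaces that are properly embedded in $M$, and their union is dense in
$\{f>0\}$.
\end{thm}

\subsection{Crossing a box}

\begin{lem}\label{cross}
Let $O$ be the interior of a box $D\times[z^-,z^+]$. Let $B\subset M$ be a
closed set that misses the side, and such that the complement of $B$ in each
face is connected. Let $\Sigma$ be an embedded piece whose boundary misses
$B\setminus O$, and let $\eta>0$.

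Then there is an embedded piece, close to $\Sigma$ over $B\setminus O$, whose
boundary misses $B$. It is disjoint from $B\cap(D\times[z^-+\eta,z^+-\eta])$.
\end{lem}

\begin{proof}
Let $X\subset D$ be the trace of $B$ on the lower face. It is compact with
connected complement. So it has arbitrarily small neighborhoods $X'\Subset X''$
which are finite unions of disjoint closed disks, one disk of $X'$ in each disk
of $X''$. Take them small, and then take $\eta'<\eta$ small. Then
$\partial\Sigma$ misses $X''\times[z^-,z^-+\eta']$, and at these heights $B$ lies
over the interior of $X'$.

Choose an interval $I\Subset(z^-,z^-+\eta')$ of regular values of $z|_\Sigma$,
and an interior point $z_1$ of $I$. In each disk of $X'\times\{z_1\}$, choose a
small disk that misses $\Sigma$. There is a diffeomorphism supported in
$X''\times I$ that preserves heights and expands these small disks onto
$X'\times\{z_1\}$. Do the same near the upper face, at a height $z_2$.

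The image $S$ of $\Sigma$ is embedded, and it misses $B$ at the heights $z_1$ and
$z_2$. It satisfies the hypotheses of Proposition~\ref{necks}, with a set $U$
whose heights are within $\eta$ of $z^\pm$. Let $Z=D\times[z_1,z_2]$. The sets
$S\cap B\cap Z$ and $(S\cap B)\setminus Z$ are compact and disjoint, and the
second one misses $\partial S$. Choose a compact domain $S^-\subset S$ that
contains the second set in its interior and misses the first.

Apply Proposition~\ref{necks}. Move $\partial S^-$ slightly, so that it avoids
the small disks. Keep only the part of $S'$ over $S^-$, and the $K_j$ attached
to it. This piece has all the required properties, except that it is not
embedded.

Apply Lemma~\ref{merge} to the two parts of each $K_j$. This makes each $K_j$
embedded. Then apply it to $S'$ and $K_1$, to $S'\cup K_1$ and $K_2$, and so on.
Property (3) of Proposition~\ref{necks} guarantees the hypotheses of the lemma.
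It persists at each step, because the modifications are made away from the
$\Gamma_j$. They are also made near the $K_j$ or near the boundary, so the other
properties persist too.
\end{proof}

\subsection{Pushing the boundary}

\begin{lem}\label{extend}
Let $0<c<c'$. Every embedded piece with boundary in $\{f>c\}$ is close over
$\{f\le c\}$ to an embedded piece with boundary in $\{f>c'\}$.
\end{lem}

\begin{proof}
Let $c_*>c$ be the supremum of the values $c'$ for which this holds, and assume
it is finite. Around each $p\in\{f=c_*\}$, take a small thin box in $\{f>c\}$
with middle slice in $D_p$. We can arrange that $f>c_*$ on the side and, if $p$
is regular, on the upper face. Take a finite subcover $O_1,\dots,O_k$ of
$\{f=c_*\}$. We list the boxes of critical points first, and we take these
pairwise disjoint. For small $\eps$, the $O_i$ cover $\{|f-c_*|\le\eps\}$, and
$f>c_*+\eps$ on those sides and upper faces. Put
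$$
B_j=\{f\le c_*+\eps\}\setminus(O_{j+1}\cup\dots\cup O_k).
$$
Then $B_0\subset\{f<c_*-\eps\}$, $B_k=\{f\le c_*+\eps\}$ and
$B_{j-1}=B_j\setminus O_j$. If Lemma~\ref{cross} applies to each pair
$(B_j,O_j)$, we pass beyond $c_*$, which is a contradiction.

So consider a face of the $j$-th box. Suppose that a component $\Omega$ of the
complement of $B_j$ in this face does not reach the side. Then
$\partial\Omega\subset B_j$. Since $f$ has no local maximum on the face, $f\le
c_*+\eps$ on $\Omega$. So $\Omega$ meets some $O_i$ with $i>j$, and $O_i$ is the
box of a regular point.

Let $z_i$ be the height in that box, and consider its maximum on
$\overline\Omega\cap\overline{O_i}$. It is not attained on the side or on a
face. So it is attained only in $O_i$, and therefore only in $\Omega$. By the
strong maximum principle, the set where it is attained is open in the face. It
is also compact, which is impossible. Hence the complement of $B_j$ in the face
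is connected.
\end{proof}

\subsection{Completeness}

\begin{lem}\label{labyrinth}
Let $0<c<c'$, with no critical value of $f$ in $[c,c']$. There is a compact set
$\mathcal{W}\subset\{c<f<c'\}$ with the following properties.
\begin{enumerate}
\item Every path from $\{f=c\}$ to $\{f=c'\}$ that avoids $\mathcal{W}$ has
length at least $1$.
\item In Lemma~\ref{extend}, the new piece can be taken disjoint from
$\mathcal{W}$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify a slightly larger shell with a product, so that $\{c\le f\le
c'\}=F\times[c,c']$ and $f$ is the second coordinate. It is enough to bound
lengths of projections to $F$ from below by a large constant. For $p=(x,f(p))$,
the disk $D_p$ is a graph over a ball of fixed radius about $x$. At distance $s$
from $x$ it satisfies $\kappa s^2\le f-f(p)\le s^2/\kappa$, with a uniform
$\kappa>0$. Put $\Lambda=10/\kappa$, and choose $R>2$ with $\kappa R^2>\Lambda$.

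For small $\eps$, take a maximal $\eps$-separated subset of $F$. Colour it with
$m$ colours, so that points of the same colour are more than $2R\eps$ apart. The
number $m$ does not depend on $\eps$. Let $c_k=c+k\Lambda\eps^2$, for those
$k\ge1$ with $c_{k+1}\le c'$. For each point $x$ of colour $k$ modulo $m$, call
\emph{wall} the part of $D_{(x,c_k)}$ over the closed ball $B(x,2\eps)$. Let
$\mathcal{W}$ be the union of the walls.

(1) Suppose that a path crosses $m$ consecutive layers of walls, and that its
projection has length less than $\eps$. Then it stays over some $B(x,2\eps)$, so
it meets a wall over that ball. There are $\asymp\eps^{-2}$ disjoint blocks of
$m$ layers. So the projection of a path that avoids $\mathcal{W}$ has length at
least a constant times $1/\eps$.

(2) Let $B_k=\{f\le c_k+\Lambda\eps^2/2\}$. The walls of layer $k$ lie in $B_k$.
The parts of their disks over the balls $B(x,R\eps)$ are the middle slices of
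thin disjoint boxes. These boxes miss $B_{k-1}$ and $\{f\le c\}$, and their
sides miss $B_k$. Since $f$ has no local maximum on a face, the complement of
$B_k$ in each face is connected.

For $k=1,2,\dots$ in turn, push the boundary out of $B_k$ by
Lemma~\ref{extend}. Then apply Lemma~\ref{cross} to $B_k$ and to each of these
boxes. The new piece misses the walls of layer $k$. It is close to the previous
one over $\{f\le c\}$ and over the earlier walls, so it still misses them. A
last application of Lemma~\ref{extend} pushes the boundary beyond $c'$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Choose $c<c_1<c_1'<c_2<c_2'<\cdots$ tending to infinity, with no critical value
in the intervals $[c_k,c_k']$. Let $\mathcal{W}_k$ be the corresponding sets
from Lemma~\ref{labyrinth}. By Lemmas~\ref{extend} and~\ref{labyrinth}, we
construct embedded pieces $\Sigma_k$ such that:
\begin{itemize}
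\item $\partial\Sigma_k\subset\{f>c_k\}$;
\item $\Sigma_1$ is close to $\Sigma$ over $\{f\le c\}$, and $\Sigma_{k+1}$ is
close to $\Sigma_k$ over $\{f\le c_k\}$;
\item $\Sigma_{k+1}$ misses $\mathcal{W}_k$.
\end{itemize}
We take the successive perturbations so small that the $\Sigma_k$ converge
smoothly, with multiplicity one, and that the limit $\Sigma_\infty$ is embedded
and misses every $\mathcal{W}_k$.

Each set $\Sigma_\infty\cap\{f\le c_k\}$ is compact, so $\Sigma_\infty$ is
properly embedded in $M$. A divergent path in $\Sigma_\infty$ crosses all but
finitely many of the shells $\{c_k\le f\le c_k'\}$, so it has infinite length.
Thus $\Sigma_\infty$ is complete.

For the last assertion, let $p\in\{f>0\}$. Apply the first one to the disk
$D_p$, with $c$ slightly larger than $f(p)$. The resulting surface lies in
$\{f>0\}$ and has a component that passes as close to $p$ as we wish. This
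component is not compact, since $f$ has no maximum on it. \qed

\section{Minimal surfaces in certain ambient spaces}

\begin{example}
In a Cartan--Hadamard manifold, the geodesic spheres are strictly convex. A
complete noncompact manifold of positive sectional curvature has a smooth
strictly convex exhaustion function \cite{GrWu}. In both cases
Theorem~\ref{main} applies.

\begin{prop}
Every Cartan--Hadamard $3$-manifold, and every complete noncompact $3$-manifold
of positive sectional curvature, contains complete properly embedded minimal
surfaces through a dense set of points.
\end{prop}

No pinching and no bound on the curvature are needed.
\end{example}

\begin{example}
Let an end be $F\times[0,\infty)$, with $F$ a closed surface and with metric
$dt^2+g_t$. The slices are strictly mean convex exactly when the area form of
$g_t$ has positive derivative. If this derivative is nowhere positive, the
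maximum principle shows that every connected properly immersed minimal surface
in the interior of the end is a slice. If it is everywhere positive,
Theorem~\ref{main} gives noncompact properly embedded ones through a dense set
of points.

The theorem applies in the same way to asymptotically flat, asymptotically
conical and asymptotically hyperbolic ends, as soon as the metric converges to
its model in the natural $C^1$ sense. The rest of the manifold plays no role. In
particular it may contain closed minimal surfaces.
\end{example}

\begin{example}
Let $\Omega$ be a smooth domain with a compact, strictly mean convex boundary
component. Let $\mathbf{d}$ be the distance to this component. Near it, the
function $-\log\mathbf{d}$ plus a constant exhausts a mean convex end of
$\Omega$. Small geodesic balls are such domains.

\begin{prop}\label{cy}
Every such domain $\Omega$ contains a complete minimal surface that is properly
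embedded in $\Omega$. In particular, every nonempty open set of every Riemannian
$3$-manifold contains a complete embedded minimal surface.
\end{prop}

So in the minimal case of the halfspace theorem of \cite{Maz}, properness cannot
be replaced by completeness and embeddedness, whatever the ambient space.
Consider for instance a closed minimal surface $\Sigma_0$ whose equidistant
surfaces have nonzero mean curvature vector pointing away from it, such as an
equator of $\mathbb{S}^3$. The halfspace theorem forbids properly immersed
minimal surfaces in a half neighborhood of $\Sigma_0$. Theorem~\ref{main} gives
complete embedded ones in the open half neighborhood, which accumulate only on
$\Sigma_0$.
\end{example}

We do not know whether every complete noncompact $3$-manifold contains a
properly embedded minimal surface. Our method also does not treat embedded
surfaces of nonzero constant mean curvature, because a Scherk surface reverses
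the orientation between opposite wings.

\end{document}
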